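\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Eb}{\mathbf{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Po}{\operatorname{Po}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\emm}{\mathrm{e}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Fs}{\mathsf{F}}
\newcommand{\Os}{\mathsf{O}}
\newcommand{\Ot}{\widetilde{O}}
\let\epsilon=\varepsilon

\title{Sampling independent sets of sparse random graphs\\ up to fugacity one}
\author{Claude}
\date{Autonomous unpublished manuscript}

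\begin{document}
\maketitle

\begin{abstract}
Bez\'akov\'a, Galanis, Goldberg and \v{S}tefankovi\v{c} gave a nearly linear sampler for the hard-core model on $G(n,d/n)$ when the fugacity $\lambda$ is below the uniqueness threshold $\lambda_c(d)\sim \emm/d$. Later methods for random graphs, based on the least adjacency eigenvalue, reach fugacities of order $d^{-1/2}$.

We show that, for all large $d$, Glauber dynamics on $G(n,d/n)$ mixes in $n^{2+o(1)}$ steps for every $\lambda\leq 1$. This includes the uniform distribution on independent sets. The constant $1$ is best possible: for every $\lambda>1$ and all large $d$, the mixing time is exponential. We obtain samplers with running time $n^{1+\theta}$ for $\lambda\leq(\log d)^{-3}$ and $n^{3/2+\theta}$ for $\lambda\leq 1$, where $\theta>0$ is arbitrary.

The proof uses the second-order term of the Bochner identity to average the interaction across an edge over the surrounding spins. The few places where averaging fails are enclosed in tree-like blocks which depend on the current independent set.
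\end{abstract}

\section{Introduction}

The hard-core model on a graph $G$ with fugacity $\lambda>0$ is the distribution $\mu_{G,\lambda}(X)=\lambda^{|X|}/Z_{G,\lambda}$ on the independent sets $X$ of $G$. The standard way to sample from it is Glauber dynamics, which repeatedly chooses a uniformly random vertex and resamples its spin given all the others. The mixing time $T_{\rm mix}(\epsilon)$ is the number of steps that this chain needs, from the worst starting state, to come within total variation distance $\epsilon$ of $\mu_{G,\lambda}$. On graphs of maximum degree $d+1$, efficient sampling is possible below the uniqueness threshold $\lambda_c(d)=d^d/(d-1)^{d+1}\sim\emm/d$ and is hard above it \cite{Weitz,SlySun}.

For the random graph $G(n,d/n)$, whose maximum degree is unbounded, a polynomial-time algorithm for $\lambda<\lambda_c(d)$ was given in \cite{SSSY}. Bez\'akov\'a, Galanis, Goldberg and \v{S}tefankovi\v{c} \cite[Theorem 1]{BGGS} reduced the running time to $n^{1+\theta}\log\frac1\epsilon$. Efthymiou and Feng \cite{EF} then proved that Glauber dynamics itself mixes in $n^{1+O(1/\log\log n)}$ steps in the same range.

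Uniqueness is not the true barrier on random graphs. Chen, Chen, Chen, Yin and Zhang \cite{CCCYZ} proved rapid mixing whenever $\lambda<1/(|\lambda_{\min}|-1)$, where $\lambda_{\min}$ is the least adjacency eigenvalue. On random $d$-regular graphs this gives $\lambda<1/(2\sqrt{d-1}-1)$. G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller \cite{GJMPPS} found a short proof through a Bochner identity. Schiller \cite{Schiller} developed a block version of that method for colourings of $G(n,d/n)$, and a revision of his paper announces rapid mixing for the hard-core model beyond uniqueness.\footnote{We have seen only the version on colourings. Its argument also ends with a least eigenvalue of order $-\sqrt d$, which for the hard-core model corresponds to $\lambda$ of order $d^{-1/2}$.} For random regular graphs, rapid mixing has been conjectured up to the reconstruction threshold $(\log d)^{2+o(1)}$; see \cite{CCCYZ,GJMPPS}.

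Our first result extends the nearly linear sampler from $\lambda\approx\emm/d$ to inverse polylogarithmic fugacity, and gives a subquadratic sampler up to $\lambda=1$. An \emph{$\epsilon$-sample} is a random independent set whose law is within total variation distance $\epsilon$ of $\mu_{G,\lambda}$. We write \emph{whp} for ``with probability tending to $1$ as $n\to\infty$''.

\begin{theorem}\label{thm:sample}
There is an absolute constant $d_0$ with the following property. For constants $d\geq d_0$, $\lambda\in(0,1]$ and $\theta>0$, there is an algorithm which, whp over $G\sim G(n,d/n)$, given $G$ and any rational $\epsilon\in(0,\frac12]$, outputs an $\epsilon$-sample from $\mu_{G,\lambda}$ in time
\[
\text{\rm (a)}\ \ n^{1+\theta}\log\tfrac1\epsilon\ \text{ if }\lambda\leq(\log d)^{-3},\qquad\qquad
\text{\rm (b)}\ \ n^{3/2+\theta}\log\tfrac1\epsilon\ \text{ in general.}
\]
\end{theorem}

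Behind Theorem~\ref{thm:sample} is a bound on the spectral gap of Glauber dynamics. Together with a converse, it locates the threshold for rapid mixing at $\lambda=1$ in the limit of large $d$.

\begin{theorem}\label{thm:fast}
Let $d\geq d_0$ and $\lambda\in(0,1]$ be constants, and let $a_n\to\infty$ arbitrarily slowly. Whp over $G\sim G(n,d/n)$, Glauber dynamics for $\mu_{G,\lambda}$ has relaxation time at most $a_nn$, and $T_{\rm mix}(\epsilon)\leq a_nn(n+\log\frac1\epsilon)$ for all $\epsilon\in(0,1)$.
\end{theorem}

\begin{theorem}\label{thm:slow}
For every $\lambda>1$ there is $d_1$ such that, for every constant $d\geq d_1$, whp over $G\sim G(n,d/n)$, Glauber dynamics for $\mu_{G,\lambda}$ has $T_{\rm mix}(1/4)=\emm^{\Omega(n)}$.
\end{theorem}

Thus, for worst-case starting states, the analogue of the above conjecture for $G(n,d/n)$ is false. Coja-Oghlan and Efthymiou \cite{CE} had earlier proved slow mixing when $\lambda$ is large enough for the typical density to exceed $(1+\epsilon_d)(\log d)/d$, for a suitable $\epsilon_d\to0$.

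The value $1$ has a simple explanation. The largest independent sets have density about $2(\log d)/d$. A chain started at one of them keeps a fraction $\lambda/(1+\lambda)$ of it occupied. When $\lambda>1$, this is a density above $(\log d)/d$, which blocks almost every other vertex. The main work is to show that there is no obstruction for $\lambda\leq1$.

\subsection{Related methods and remaining questions}

Our starting point is the discrete Bochner identity of \cite{BCDP,KKO}, as applied to the hard-core model in \cite{GJMPPS}; see \cite{ChenLiu,Wang,Schiller} for other recent uses of the method. The identity contains a nonnegative second-order term, which is discarded in \cite{GJMPPS} and which we use throughout. We rely on the spectral gap for arbitrary trees \cite{EHSV,CYYZ}. Our reduction to configurations in local equilibrium is in the spirit of the locally stationary distributions of \cite{LMRRW}. Enclosing bad vertices in buffered tree-like blocks is a familiar device on $G(n,d/n)$ \cite{MosselSly,Schiller}, although there the blocks depend only on the graph.

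All our results need $d$ to be large. We do not prove nearly linear running time for $(\log d)^{-3}<\lambda\leq1$, and we do not treat random regular graphs. Theorem~\ref{thm:slow} does not rule out efficient sampling for $\lambda>1$, for instance from a well-chosen starting state.

\section{Proof outline for Theorems~\ref{thm:sample} and~\ref{thm:fast}}\label{sec:outline}

For the hard-core model on a graph $H$, let $\Eb_v$ and $\Var_v$ denote expectation and variance given the spins of all vertices other than $v$. Let $\Lc=\sum_v(\mathrm{Id}-\Eb_v)$, and let $\gap(H)$ be its least nonzero eigenvalue. Equivalently, $\gap(H)$ is the best constant in the Poincar\'e inequality $\gap(H)\Var f\leq\sum_v\Eb\Var_vf$. Glauber dynamics has the positive semidefinite transition matrix $\mathrm{Id}-\Lc/|V(H)|$. The following result was proved for trees, and passes to forests by tensorisation.

\begin{lemma}[\cite{EHSV,CYYZ}]\label{lem:tree}
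There is an absolute constant $\gamma\in(0,\frac15]$ such that $\gap(T)\geq\gamma$ for every forest $T$ and every $\lambda\in(0,1]$.
\end{lemma}

We fix the absolute constants
\[\eta=\gamma/100,\qquad r=\lceil100/\eta\rceil^2,\qquad \rho=10^5r,\]
and use the notation
\[L=\log d,\qquad \zeta=d^{-1/1000},\qquad n_0=n\emm^{-L^2/2},\qquad [S]=d|S|/n\quad\text{for a vertex set }S.\]
Throughout, $d$ is sufficiently large and $n$ is sufficiently large in terms of $d$. Outside Section~\ref{sec:slow} and the running-time bounds, the constants in $O(\cdot)$ are absolute. The notation $\Ot(\cdot)$ also hides a factor $L^{O(1)}$. A term $o_n(1)$ tends to $0$ as $n\to\infty$, and a term $o_d(1)$ is arbitrarily small once $d$ and then $n$ are large, uniformly in $\lambda\leq1$. We write $N(v)$ for the neighbourhood of $v$, $B_j(v)$ for the ball of radius $j$, $\deg_Uv=|N(v)\cap U|$, and $e(A)$ for the number of edges inside $A$.

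\begin{definition}
A graph $H$ is \emph{typical} if it has the following properties.
\begin{enumerate}[label={\rm(P\arabic*)}]
\item The maximum degree is at most $\log n$. The set $V_*$ of vertices with $|\deg v-d|>d^{2/3}$ satisfies $\sum_{v\in V_*}(1+\deg v)\leq n_0$.
\item Every set $S$ with $|S|\leq nd^{-60r}$ satisfies $e(S)\leq(1+\frac1{28r})|S|$.
\item If $K\geq L$ and $H[S]$ has maximum degree at most $K$, then the least adjacency eigenvalue of $H[S]$ is at least $-O(\sqrt{KL}\log(\emm K/L))$.
\item Let $U,W$ be disjoint sets, let $l\in\{0,1\}$, and let $\psi:\mathbb Z_{\geq0}\to[0,1]$ have $\sum_k\psi(k)\leq L^4$. Put $\bar Y=(n-|U|-|W|)\,\Eb\psi(\Po([U]))\Pr(\Po([W])=l)$, where $\Po$ denotes a Poisson variable. Then
\[\Big|\sum_{u\notin U\cup W}\psi(\deg_Uu)\one\{\deg_Wu=l\}-\bar Y\Big|\leq\zeta\bar Y+L^7\zeta^{-1}(|U|+|W|+n_0).\]
\item Let $A,S$ be disjoint sets with $i=[A]\in[L,L^5]$, and put $a=de(A)/n$. Let $J\subseteq A$, and let $(\alpha,c)$ be $(0,1)$ or $(\frac1{50},0.9)$. If $\deg_Ju\leq\alpha[J]$ for all $u\in S$, then
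\[[S]\,(c[J]-L)\leq i(L+3-\log i)-\big(\tfrac12i^2-a\log i\big)_+.\]
\end{enumerate}
\end{definition}

By (P5) with $S=\emptyset$, every independent set $X$ of a typical graph has $[X]\leq2L$. By (P2) and Hall's theorem, the edges inside any set of at most $nd^{-60r}$ vertices can be oriented with all out-degrees at most $2$. The next three lemmas are proved in Sections~\ref{sec:random}, \ref{sec:small} and~\ref{sec:one}, respectively.

\begin{lemma}\label{lem:typical}
Whp, $G\sim G(n,d/n)$ is typical and remains so after the deletion of any set of at most $\log n$ vertices.
\end{lemma}

\begin{lemma}\label{lem:small}
Let $H$ be typical with girth at least $5$, and let $\lambda\leq L^{-3}$. Then every induced subgraph $H'$ of $H$ has $\gap(H')\geq\frac12$.
\end{lemma}

\begin{lemma}\label{lem:large}
Let $H$ be typical with girth greater than $3\rho$, and let $L^{-3}\leq\lambda\leq1$. Then $\gap(H)\geq\eta/4$.
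\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
We first show that $\gap(G-v)\geq\delta$ implies $\gap(G)\geq\delta/4$, for any graph $G$ and any $\lambda,\delta\leq1$. Let $c=\Eb[f\mid v\notin X]$. Comparing each $X\ni v$ with $X\setminus\{v\}$ gives
\[\Var f\leq\Eb(f-c)^2\leq(1+2\lambda)\Eb\big[\one\{v\notin X\}(f-c)^2\big]+2(1+\lambda)\Eb\Var_vf\leq\frac4\delta\sum_z\Eb\Var_zf.\]

Now let $R$ be the set of vertices of $G\sim G(n,d/n)$ on cycles of length at most $3\rho$. Its expected size is bounded independently of $n$, so $H=G-R$ is typical whp. By Lemmas~\ref{lem:small} and~\ref{lem:large}, whp
\begin{equation}\label{eq:gapG}
\gap(G)\geq4^{-|R|-1}\eta\quad\text{simultaneously for all }\lambda\in(0,1].
\end{equation}
The relaxation time is $n/\gap(G)$, and $T_{\rm mix}(\epsilon)\leq\lceil\frac n{\gap(G)}\log\frac1{\epsilon\mu_{\min}}\rceil$ with $\mu_{\min}\geq(\lambda/2)^n$. Markov's inequality for $|R|$ completes the proof.
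\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
(a) The proof of \cite[Theorem 1]{BGGS} uses the hypothesis $\lambda<\lambda_c(d)$ only to bound spectral independence. Its Sections 2 and 4.2 establish the following implication for constants $d\geq1$ and $\lambda>0$. Suppose that, for all constants $D,c>0$, whp the marginal of $\mu_{G,\lambda}$ on the vertices of degree at most $D$ is $(c\log n)$-spectrally independent. Then there is a sampler as in (a). For this hypothesis it suffices that, under every feasible pinning, the correlation matrix of the non-constant spins has largest eigenvalue at most $c\log n$.

A pinning leaves the hard-core model on an induced subgraph $G'$. By Lemma~\ref{lem:small} and the preceding proof, $\gap(G')\geq4^{-|R|}/2$. Writing $X_v=\one\{v\in X\}$, the Poincar\'e inequality gives
\[\Var\Big(\sum_vb_vX_v\Big)\leq2\cdot4^{|R|}\sum_vb_v^2\Var X_v\quad\text{for all real }(b_v).\]
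So the eigenvalue is at most $2\cdot4^{|R|}$, which is at most $c\log n$ whp.

(b) We anneal along a schedule with bounded $\chi^2$-steps, as in \cite{SVV}. Let $h=1/\lceil\sqrt n\rceil$, $J=\lceil2h^{-1}\log n\rceil$ and $\lambda_j=\lambda(1+h)^{j-J}$. Start from the empty set. For $j=0,\dots,J$, run $T=\lceil n\log n\log(n^2/\epsilon)\rceil$ steps of Glauber dynamics for $\mu_j=\mu_{G,\lambda_j}$.

By \eqref{eq:gapG}, whp $\gap(G)\geq1/\log n$, and hence $\Var|X|\leq n\log n$, at every fugacity in $(0,1]$. This variance is the second derivative of $\log Z$ with respect to $\log\lambda$. Therefore
\[\|\mu_{j-1}/\mu_j\|_{L^2(\mu_j)}^2=Z_{G,\lambda_{j-2}}Z_{G,\lambda_j}/Z_{G,\lambda_{j-1}}^2\leq\exp(h^2n\log n)\leq n.\]
The corresponding quantity for the initial state is $Z_{G,\lambda_0}\leq\emm$, since $\lambda_0\leq1/n$. Each stage thus adds at most $\sqrt n\,\emm^{-T/(n\log n)}\leq\epsilon/(J+1)$ to the total variation error. Each step inspects at most $\log n$ neighbours, and the running time follows.
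\end{proof}

\section{Spectral gap via second differences}\label{sec:bochner}

\subsection{Preliminaries}

Let $X\sim\mu_{H,\lambda}$ with $\lambda\leq1$, and put $p=\lambda/(1+\lambda)\leq\frac12$ and $q=1-p$. A vertex $u$ is \emph{free} if neither it nor any neighbour is in $X$. Let $F_u$ be the indicator of this event, and let $N_u$ be the number of free neighbours of $u$. Fix a function $f$. For free $u$, put $g_u(X)=f(X\cup\{u\})-f(X)$. For an edge $e=uv$ and a vertex $z\notin B_1(u)$, define
\[M_u=F_ug_u^2,\qquad I_e=2pF_uF_vg_ug_v,\qquad D_{u,z}=pF_uF_z\big(g_u(X\cup\{z\})-g_u(X)\big)^2.\]
Let $D_u=\sum_zD_{u,z}$ and $Q_u=M_u+D_u$. We write $\Mc,\Dc,\Qc$ for the sums over $u$ of $\Eb M_u,\Eb D_u,\Eb Q_u$, and $\Ic=\sum_e\Eb I_e$. Note that $\Eb_zD_{u,z}=F_u\Var_zg_u$. So $D_u$ measures the Dirichlet form of $g_u$ in the model conditioned on $u$ being free.

\begin{lemma}[Bochner identity, cf.\ \cite{BCDP,KKO,GJMPPS}]\label{lem:bochner}
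We have $\langle f,\Lc f\rangle=p\Mc$ and $\|\Lc f\|^2=p(\Mc+\Dc+\Ic)$. Hence $\gap(H)\geq\delta$ if and only if $\Ic\geq-(1-\delta)\Mc-\Dc$ for every $f$.
\end{lemma}
\begin{proof}
The function $f_u=(\mathrm{Id}-\Eb_u)f$ equals $(X_u-p)g_u(X\setminus\{u\})$ if $u$ has no neighbour in $X$, and is zero otherwise. Hence $\|f_u\|^2=p\Eb M_u$. For an edge $e=uv$, the product $f_uf_v$ vanishes unless both ends are free, so $2\langle f_u,f_v\rangle=p\Eb I_e$. For $z\notin B_1(u)$, the projections $\Eb_u$ and $\Eb_z$ commute, so $\langle f_u,f_z\rangle=\|(\mathrm{Id}-\Eb_z)f_u\|^2=p\Eb D_{u,z}$. Summing gives both identities. Finally, $\gap(H)\geq\delta$ is equivalent to $\Lc^2\succeq\delta\Lc$.
\end{proof}

\subsection{The cost of being free}

The term $I_{uv}$ is supported on the event that all neighbours of $u$ are unoccupied. A function which is large on such an event must have a large Dirichlet form. For $a>0$ and $s\geq0$, let
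\[\Gamma_a(s)=\int_0^\infty\exp\big(-at-s(1-\emm^{-t})\big)\,dt=\int_0^1(1-\tau)^{a-1}\emm^{-s\tau}\,d\tau.\]
Using $1-\tau\leq\emm^{-\tau}$, or splitting the integral at $\tau=b\in(0,1)$, we get
\begin{equation}\label{eq:Gamma}
\Gamma_2(s)\leq\frac1{s+1},\qquad\Gamma_a(s)\leq\frac1{(1-b)s}+\frac{\emm^{-bs}}a.
\end{equation}

\begin{lemma}\label{lem:hardy}
On a finite product probability space, let $A_i$ be an event determined by coordinate $i$. Let $F$ be the indicator of $\bigcap_iA_i$, and let $s=\sum_i(1-\Pr(A_i))$. Then every function $h$ satisfies
\[\Eb[Fh^2]\leq\Gamma_a(s)\Big(a\Eb h^2+\sum_i\Eb\Var_ih\Big).\]
\end{lemma}
\begin{proof}
Let $\mathcal N=\sum_i(\mathrm{Id}-\Eb_i)$, so that $\emm^{-t\mathcal N}=\bigotimes_i(\emm^{-t}\mathrm{Id}+(1-\emm^{-t})\Eb_i)$. Regard indicators as multiplication operators. Since $\|\one_{A_i}\Eb_i\one_{A_i}\|=\Pr(A_i)$, we have $\|F\emm^{-t\mathcal N}F\|\leq\exp(-s(1-\emm^{-t}))$. Integrating against $\emm^{-at}$ gives
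\[\|F(a+\mathcal N)^{-1/2}\|^2=\|F(a+\mathcal N)^{-1}F\|\leq\Gamma_a(s).\]
Apply this to $(a+\mathcal N)^{1/2}h$.
\end{proof}

Suppose that $H$ has girth at least $5$, and let $uv$ be an edge. Condition on the spins outside $N(u)\setminus\{v\}$, and suppose that $v$ is free. Let $k$ be the number of vertices of $N(u)\setminus\{v\}$ with no neighbour in $X$. These vertices are occupied independently with probability $p$. The vertex $u$ is free exactly when none is occupied, and then $N_u=k+1$. Writing $\Eb'$ for the conditional expectation, Lemma~\ref{lem:hardy} gives
\begin{equation}\label{eq:star}
\Eb'[pN_uF_uh^2]\leq p(k+1)\Gamma_a(pk)\,\Eb'\Big[ah^2+\sum_{z\in N(u)\setminus\{v\}}\Var_zh\Big].
\end{equation}
For fixed $v$, the sets $N(u)\setminus\{v\}$ with $u\in N(v)$ are disjoint. We combine \eqref{eq:star} with the inequality
\begin{equation}\label{eq:amgm}
|I_{uv}|\leq F_uF_v\Big(\beta\,pN_ug_v^2+\frac p\beta\,\frac{g_u^2}{N_u}\Big)\qquad(\beta>0).
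\end{equation}
Summed over $v\in N(u)$, the last terms in \eqref{eq:amgm} total at most $(p/\beta)M_u$.

\begin{lemma}\label{lem:sparse}
Let $H$ have girth at least $5$, and let $E'$ be a set of edges which can be oriented with out-degrees at most $2$. Then $\sum_{e\in E'}\Eb|I_e|\leq\beta\Dc+(4\beta+p/\beta)\Mc$ for every $\beta>0$.
\end{lemma}
\begin{proof}
For an edge directed from $v$ to $u$, use \eqref{eq:amgm}. By \eqref{eq:star} with $a=2$ and \eqref{eq:Gamma}, we have $\Eb[pN_uF_uF_vg_v^2]\leq2\Eb M_v+\sum_{z\in N(u)\setminus\{v\}}\Eb D_{v,z}$. Now sum over the edges.
\end{proof}

\subsection{Inverse polylogarithmic fugacity}\label{sec:small}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
We work in $H'$ and split $\Ic$ into three parts. Let $K=\lceil8L/p\rceil$.

First consider the edges with an end of degree greater than $2d$. By (P1), they lie inside a set of at most $n_0$ vertices. Lemma~\ref{lem:sparse} with $\beta=\sqrt p$ bounds their contribution by $5\sqrt p\,\Qc$ in absolute value.

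Next consider the other edges $uv$, on the event $\max\{N_u,N_v\}>K$. For $k\geq K$, \eqref{eq:Gamma} with $b=\frac12$ gives $p(k+1)\Gamma_{1/d}(pk)\leq5$. By \eqref{eq:star},
\[\Eb\big[\one\{N_u>K\}\,pN_uF_uF_vg_v^2\big]\leq\frac5d\Eb M_v+5\sum_{z\in N(u)\setminus\{v\}}\Eb D_{v,z}.\]
The sum over the at most $2d$ neighbours $u$ of $v$ is at most $10\Eb Q_v$. By \eqref{eq:amgm} with $\beta=\sqrt p$, this part is at most $11\sqrt p\,\Qc$ in absolute value.

For each $X$, what remains is $p\,g^{\mathsf T}Ag$, where $A$ is the adjacency matrix of the graph induced by the free vertices $u$ with $\deg u\leq2d$ and $N_u\leq K$. This graph has maximum degree at most $K$. By (P3), its contribution is at least $-O(\sqrt p\,L\log\frac1p)\Mc$.

Since $p\leq L^{-3}$, we get $\Ic\geq-o_d(1)\Qc$, and Lemma~\ref{lem:bochner} applies.
\end{proof}

\section{Configurations in local equilibrium}\label{sec:balance}

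In this section and the next, $H$ and $\lambda$ are as in Lemma~\ref{lem:large}. Here we show that only configurations which pass certain local tests matter in Lemma~\ref{lem:bochner}. We then show that, in such a configuration, almost every vertex is unlikely to be free given the spins far from it.

\subsection{Messages and tests}

For $1\leq j\leq\rho$, let $\Fc^{(j)}_w$ be generated by the spins outside $B_j(w)$. The ball $B_{\rho+1}(w)$ induces a tree, which has one \emph{branch} for each $z\in N(w)$. Let $x^{(j)}_{z\to w}$ be the probability that $z\in X$, given $\Fc_w^{(j)}$ and given $w\notin X$. It lies in $[0,p]$, and depends only on the spins in the branch of $z$ at distance $j+1$ from $w$. With $\phi(R)=R/(1+R)$, the tree recursion reads
\begin{equation}\label{eq:BP}
x^{(1)}_{z\to w}=p\,\one\{X\cap N(z)\subseteq\{w\}\},\qquad
x^{(j+1)}_{z\to w}=\phi\Big(\lambda\prod_{y\in N(z)\setminus\{w\}}\big(1-x^{(j)}_{y\to z}\big)\Big).
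\end{equation}
Let $s^{(j)}_w=\sum_{z\in N(w)}x^{(j)}_{z\to w}$ and $k_w=s^{(1)}_w/p$. Let $\mathcal G_w\in\Fc_w^{(\rho)}$ be the event that at least $0.99d$ neighbours $z$ of $w$ have $x^{(\rho)}_{z\to w}\geq0.99L/d$. A \emph{test} is one of the following $O(\log n)$ families $(\xi_w)_{w\in V(H)}$ of functions of $X$:
\begin{enumerate}[label=(T\arabic*)]
\item $\xi_w=\pm(X_w-\lambda F_w)$;
\item $\xi_w=\pm\one\{k_w=k\}\,(F_w-q^k(1-X_w))$, for an integer $0\leq k\leq\log n$;
\item $\xi_w=F_w\big(\one\{k_w\leq s_w^{(2)}/(2\lambda)\}-\exp(-s_w^{(2)}/(8\lambda))\big)$;
\item $\xi_w=\one_{\mathcal G_w}\big(\one\{s_w^{(r)}<0.8L\}-\emm^{-L^2}\big)$.
\end{enumerate}
Each $\xi_w$ takes values in $[-1,1]$ and depends only on the spins in $B_{\rho+1}(w)$.

\begin{lemma}\label{lem:tests}
Every test satisfies $\Eb[\xi_w\mid\Fc_w^{(\rho)}]\leq0$.
\end{lemma}
\begin{proof}
For (T1), condition on all spins other than that of $w$. For (T2), given $\Fc_w^{(1)}$ and $w\notin X$, the vertex $w$ is free with probability $q^{k_w}$.

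For the other tests we use the following observation. If the root of a tree has marginal $x$, then, given that the root is unoccupied, all its children are unoccupied with probability $x/(\lambda(1-x))\geq x/\lambda$. So, given $\Fc_w^{(2)}$ and $F_w=1$, the variable $k_w$ is a sum of independent indicators with mean at least $s_w^{(2)}/\lambda$. The Chernoff bound gives the claim for (T3).

For (T4), condition on $\Fc^{(\rho)}_w$ and on $w\notin X$, and assume $\mathcal G_w$. The variables $Y_z=x^{(r)}_{z\to w}$ are then independent. Fix $z$, and put $x=\Eb Y_z=x^{(\rho)}_{z\to w}$ and $\Sigma=\sum_{y\in N(z)\setminus\{w\}}x^{(\rho-1)}_{y\to z}$. Let $k$ count the children of $z$ which have no occupied child, so that $x^{(2)}_{z\to w}\leq\lambda q^k$. Both $Y_z$ and $x^{(2)}_{z\to w}$ are conditional expectations of $X_z$, the second given more spins. By Jensen's inequality and the observation,
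\[\Eb Y_z^2\leq\Eb\big[X_z\,x^{(2)}_{z\to w}\big]\leq x\lambda\,\Eb[q^k\mid z\in X]\leq x\lambda\,\emm^{-q\Sigma}\leq x\lambda\,4^{-\Sigma/3}\leq2x^{4/3}.\]
The last step uses $x\geq\frac\lambda24^{-\Sigma}$, which follows from \eqref{eq:BP}.

Let $\tau=d^{-1/20}$. If $x\leq d^{-0.9}$, then $\Eb\min\{Y_z,\tau\}\geq x-\Eb Y_z^2/\tau\geq(1-2d^{-1/4})x$. Otherwise $\Eb\min\{Y_z,\tau\}\geq\tau x\geq L/d$. Thus $\sum_z\min\{Y_z,\tau\}$ has mean at least $0.97L$. By the Chernoff bound, $s_w^{(r)}<0.8L$ has probability at most $\emm^{-\Omega(L/\tau)}\leq\frac12\emm^{-L^2}$. Deleting $w$ from $X$ does not change $s^{(r)}_w$, so dropping the condition $w\notin X$ costs a factor of at most $1+\lambda\leq2$.
\end{proof}

Let $\operatorname{def}(X)$ be the maximum of $\sum_w\xi_w(X)$ over all tests. Call $X$ \emph{balanced} if $\operatorname{def}(X)\leq2n^{0.9}$.

\begin{lemma}\label{lem:unbalanced}
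For every $f$ and every vertex $v$, we have $\Eb[M_v\one\{\operatorname{def}(X)>n^{0.9}\}]\leq n^{-1/4}\Eb Q_v$.
\end{lemma}
\begin{proof}
In this proof, expectations and norms are conditional on $F_v=1$. Put $h=g_v$ and fix a test. For $\dist(w,v)>\rho+1$, the event $F_v=1$ belongs to $\Fc_w^{(\rho)}$. For these $w$, let $\bar\xi_w=\xi_w-\Eb[\xi_w\mid\Fc_w^{(\rho)}]\geq\xi_w$, and let $\Xi$ be the sum of the $\bar\xi_w$. Balls of bounded radius have $n^{o(1)}$ vertices by (P1). So $\sum_w\xi_w>n^{0.9}$ implies $\Xi\geq n^{0.9}/2$.

Let $\Xi_w$ and $h_w$ be the conditional expectations of $\Xi$ and $h$ given $\Fc_w^{(\rho)}$. Then $|\Xi-\Xi_w|\leq n^{o(1)}$, $|\Xi_w|\leq2n$ and $\Eb[\bar\xi_w\Xi_wh_w^2]=0$. Hence
\[\Eb[\Xi^2h^2]=\sum_w\Eb\big[\bar\xi_w\big((\Xi-\Xi_w)h^2+\Xi_w(h^2-h_w^2)\big)\big]\leq n^{1+o(1)}\|h\|^2+8n\|h\|\sum_w\|h-h_w\|.\]
Lemma~\ref{lem:tree}, applied in each ball $B_\rho(w)$, gives $\sum_w\|h-h_w\|^2\leq n^{o(1)}\Eb D_v$. By Cauchy--Schwarz, $\Eb[\Xi^2h^2]\leq n^{3/2+o(1)}\Eb Q_v$. Divide by $n^{1.8}/4$ and sum over the tests.
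\end{proof}

\subsection{Balanced configurations have few light vertices}

Put $h_w=s_w^{(r)}$ if $\deg w\leq2d$, and $h_w=0$ otherwise. Call $w$ \emph{light} if $h_w<0.8L$. To count light vertices we need a consequence of (P4).

\begin{lemma}\label{lem:twostep}
Let $[U]\leq L^5$ and let $\psi$ be as in {\rm(P4)}. Suppose that $d\pi\geq\zeta^{-5}$, and that $\Eb\psi(\Po(\kappa'))\geq\pi$ for all $\kappa'\geq0$ with $[U]-1\leq\kappa'\leq[U]$. Then all but at most $\zeta^2|U|+n_0$ vertices $w$ satisfy
\[\sum_{u\in N(w)\setminus U}\psi\big(\deg_{U\setminus\{w\}}u\big)\geq(1-4\zeta)d\pi.\]
\end{lemma}
\begin{proof}
Otherwise there is a set $W$ of $\lceil\zeta^2|U|+n_0\rceil$ vertices violating the inequality, and $[W]\leq\zeta/2$. Apply (P4) to $(U\setminus W,W)$ with $l=1$. Here $\bar Y\geq(1-\zeta)d\pi|W|$, and the additive error is at most $3L^7\zeta^{-3}|W|\leq\zeta d\pi|W|$. So the sum in (P4) is at least $(1-3\zeta)d\pi|W|$. On the other hand, if $w$ is the only neighbour of $u$ in $W$, then $\deg_{U\setminus W}u=\deg_{U\setminus\{w\}}u$. So the same sum is less than $(1-4\zeta)d\pi|W|$, a contradiction.
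\end{proof}

\begin{lemma}\label{lem:light}
A balanced configuration has at most $nd^{-63r}$ light vertices.
\end{lemma}
\begin{proof}
Let $X$ be balanced, let $\Fs$ be its set of free vertices, and let $U=X\cup\Fs$. Put
\[m=[X]\leq2L,\qquad t=\lambda d\emm^{-m},\qquad\kappa=[U],\qquad K=\lfloor L/(100p)\rfloor.\]
Then $q^{K+1}\leq\zeta^{10}$. By (T1), $[\Fs]=m/\lambda+o_n(1)$ and $\kappa=m/p+o_n(1)\leq L^5$. For $u\notin X$ we have $k_u=\deg_Uu$. Let $\Fs_k$ and $\Os_k$ consist of the vertices with $k_u=k$ in $\Fs$ and outside $U$, respectively. By (T2),
\begin{equation}\label{eq:T2}
|\Fs_k|=q^k(|\Fs_k|+|\Os_k|)+O(n^{0.9}).
\end{equation}
Since $q^{-k}-1\geq\lambda k$, the set $S=\bigcup_{k\leq K}\Os_k$ satisfies
\begin{equation}\label{eq:S}
[S]\geq\lambda\sum_{k\leq K}k[\Fs_k]-o_n(1).
\end{equation}
Steps 1--4 establish the mean-field equation $m\approx t$, and Step 5 deduces the lemma from it.

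\medskip\noindent\emph{Step 1: $t\leq m+\Ot(\zeta)$.}
Use \eqref{eq:T2} and (P4), with $W=\emptyset$, $l=0$ and $\psi(k)=q^k$. This gives $[\Fs]\geq\frac12d\emm^{-m}-\Ot(\zeta^{-1})$. Since $[\Fs]=\Ot(1)$, we get $m\geq0.99L$.

Now take $\psi_*(k)=q^{k-K-1}\one\{k>K\}$. For $\kappa-1\leq\kappa'\leq\kappa$, we have $q\kappa'\geq0.49L/p\geq49K$, and so
\begin{equation}\label{eq:psi}
\Eb\psi_*(\Po(\kappa'))=q^{-K-1}\emm^{-p\kappa'}\Pr(\Po(q\kappa')>K)=(1-O(\zeta))\,q^{-K-1}\emm^{-p\kappa'}.
\end{equation}
Let $b=\sum_{k>K}[\Fs_k]$. By \eqref{eq:T2} and (P4) with $\psi_*$, we get $b=(1+O(\zeta))t/\lambda+\Ot(\zeta^9)$. Since $b\leq[\Fs]$, it follows that $t=O(L)$ and
\begin{equation}\label{eq:b}
b=t/\lambda+\Ot(\zeta),\qquad t\leq m+\Ot(\zeta).
\end{equation}

\noindent\emph{Step 2: $t\geq\frac15\log L$.}
This is the step which fails for $\lambda>1$. Suppose that $t<\frac15\log L$. Let $A=X\cup\bigcup_{k\leq K}\Fs_k$ and $i=[A]=\kappa-b$. Since $m=L+\log\lambda-\log t$, we have
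\[i\geq\frac{m-t}p-1\geq\frac{L+\log\lambda-\frac25\log L}p-1\geq\max\Big\{\frac{0.9L}p,\ 2L-\log L\Big\}.\]
For the second term of the maximum, use $p\leq\frac12$ if $\lambda\geq\frac12$, and $p\leq\frac13$ otherwise.

Every edge inside $A$ joins two free vertices. So \eqref{eq:S} gives $a=de(A)/n\leq[S]/(2\lambda)+1\leq[S]i/L+1$. Each vertex of $S$ has at most $K\leq i/50$ neighbours in $A$. By (P5) with $J=A$,
\[[S]\Big(0.9i-L-\frac{i\log i}L\Big)\leq i\Big(L+3-\log i-\frac i2\Big)+\log i\leq i\Big(3-\frac12\log L\Big)+\log i.\]
The left side is nonnegative and the right side is negative, a contradiction.

\medskip\noindent\emph{Step 3: messages of depth two.}
Call $w$ \emph{$j$-good} if
\[\sum_{z\in N(w)\setminus\{y\}}x^{(j)}_{z\to w}\geq t-\zeta L^{c_j}\quad\text{for every vertex }y.\]
Here $c_2,c_4,\dots,c_\rho$ are sufficiently large absolute constants, chosen in this order. Let $W_j$ consist of $V_*$ and the vertices which are not $j$-good.

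For $u\in N(w)\setminus U$, \eqref{eq:BP} gives $x^{(2)}_{u\to w}=\phi(\lambda q^k)$ with $k=\deg_{U\setminus\{w\}}u$. Hence $x^{(2)}_{u\to w}\geq(1-\zeta)\lambda q^{K+1}\psi_*(k)$, and each of these lower bounds is at most $\zeta^{10}$. By \eqref{eq:psi} and Step 2, Lemma~\ref{lem:twostep} applies to $\psi_*$ with $d\pi=(1-O(\zeta))q^{-K-1}t/\lambda\geq\zeta^{-5}$. It shows that all but $\zeta^2|U|+n_0$ vertices are $2$-good. Thus $[W_2]\leq\zeta$.

\medskip\noindent\emph{Step 4: $m=t+\Ot(\zeta)$.}
We have $\kappa\geq1.9L$ and $K\leq\kappa/50$. So (P5) with $A=J=U$ gives $[S](0.9\kappa-L)\leq\kappa L$, and hence $[S]\leq3L$. Every $2$-good vertex has $s_w^{(2)}\geq t/2$. By (T3) and by \eqref{eq:S}, respectively,
\[\sum_{k\leq t/(4\lambda)}[\Fs_k]\leq\emm^{-t/16}[\Fs]+3\zeta,\qquad\sum_{t/(4\lambda)<k\leq K}[\Fs_k]\leq\frac{13L}t.\]
By Step 2, both sums are $o_d(1)[\Fs]$. So $b=(1-o_d(1))[\Fs]$, and \eqref{eq:b} gives $t\geq0.98L$. But then $K\leq t/(4\lambda)$, so the second sum is empty, while the first is $\Ot(\zeta)$. Thus $[\Fs]-b=\Ot(\zeta)$, which gives $m=t+\Ot(\zeta)$. In particular $t=L-O(\log L)$.

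\medskip\noindent\emph{Step 5: shrinking the exceptional set.}
Suppose that $j\leq\rho-2$ is even and $[W_j]\leq\zeta$. Let $u\in N(w)\setminus W_j$ have no neighbour in $W_j\setminus\{w\}$. By \eqref{eq:BP} and Step 4, each $z\in N(u)\setminus\{w\}$ satisfies
\[x^{(j+1)}_{z\to u}\leq\lambda\emm^{-t+\Ot(\zeta)}=(1+\Ot(\zeta))\,t/d.\]
Since $\deg u\leq d+d^{2/3}$, another application of \eqref{eq:BP} gives $x^{(j+2)}_{u\to w}\geq(1-\Ot(\zeta))\,t/d$.

Apply Lemma~\ref{lem:twostep} to $W_j$, with $\psi(k)=\one\{k=0\}$ and $\pi=1-\zeta$. All but $\zeta^2|W_j|+n_0$ vertices $w$ have at least $(1-5\zeta)d$ such neighbours $u$. These vertices are $(j+2)$-good, so $|W_{j+2}|\leq\zeta^2|W_j|+2n_0$. When $j+2=\rho$, they also satisfy $\mathcal G_w$. By induction, $\mathcal G_w$ fails for at most $\zeta^{\rho-2}n+3n_0\leq nd^{-99r}$ vertices. By (T4) and (P1), the number of light vertices is at most $nd^{-99r}+n\emm^{-L^2}+2n^{0.9}+n_0\leq nd^{-63r}$.
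\end{proof}

\section{Spectral gap up to fugacity one}\label{sec:one}

From now on all messages have depth $r$, and we drop the superscript $(r)$. We repeatedly use the following fact, which holds because $B_{2r+1}(w)$ induces a tree.
\begin{itemize}
\item[$(*)$] The message $x_{z\to w}$ can depend on the spins in $B_r(u)$ only if some path $w,z,\dots$ with at most $2r+1$ edges ends at $u$. For given $u$ and $w$, this happens for at most one $z$.
\end{itemize}

\subsection{Blocks which depend on the configuration}

We enclose the vertices with small $h_w$ in a sparse block. It is important that resampling the block does not change the block.

\begin{lemma}\label{lem:cells}
There is a set $\Omega_0$ of configurations, containing all balanced ones, and a partition of $\Omega_0$ into \emph{cells}, as follows. Each cell has a \emph{block} $B\subseteq V(H)$ with $|B|\leq nd^{-60r}$, and consists of all independent sets with a given restriction to $V(H)\setminus B$. If $X$ is in the cell and $h_w(X)<\frac34L$, then $B_r(w)\subseteq B$.
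\end{lemma}
\begin{proof}
For a set $W$, let $B(W)=\bigcup_{w\in W}B_r(w)$. Say that $z\in N(w)$ \emph{points to} $W$ if some path $w,z,\dots$ with at most $2r+1$ edges ends in $W$. Call $W$ \emph{closed for $X$} if each $w\in W$ either has degree greater than $2d$ or satisfies
\[\sum_{z\in N(w)\text{ not pointing to }W}x_{z\to w}(X)<\tfrac34L.\]
A union of closed sets is closed, and $\{w\}$ is closed if $h_w<\frac34L$. By $(*)$, whether $W$ is closed depends only on the spins outside $B(W)$.

Let $X$ be balanced and put $n_1=nd^{-62r}$. We claim that a closed set $W$ with $|W|\leq2n_1$ has $|W|\leq n_1$. Let $W_0$ be the set of light vertices in $W$. Each $w\in W\setminus W_0$ has at least three neighbours pointing to $W$, since $s_w\geq0.8L$. Choose a path for each of three such neighbours. Let $P$ be the graph formed by $W$ and all chosen paths. It has at most $7r|W|$ vertices. Its degrees are at least $3$ on $W\setminus W_0$ and at least $2$ outside $W$. By (P2),
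\[|W|-3|W_0|\leq2|E(P)|-2|V(P)|\leq\frac{|V(P)|}{14r}\leq\frac{|W|}2.\]
So $|W|\leq6|W_0|\leq n_1$ by Lemma~\ref{lem:light}, proving the claim.

By the claim, the union $W$ of all closed sets of size at most $n_1$ is itself closed and has size at most $n_1$. Define the cell of $X$ to consist of the independent sets $X'$ which agree with $X$ outside $B=B(W)$. Then $W$ is closed for each such $X'$. If $W'$ is closed for $X'$ and $|W'|\leq n_1$, then $W\cup W'$ is closed for $X'$, and hence for $X$. The claim then gives $W'\subseteq W$.

Thus $W$ is the largest closed set of size at most $n_1$ for every member of the cell. It follows that two cells which meet are equal, and that $W$ contains every $w$ with $h_w(X')<\frac34L$. Finally, by (P1), adding all neighbours to a set of size $s$ gives at most $(2d+1)s+n_0$ vertices. So $|B|\leq(2d+2)^rn_1\leq nd^{-60r}$.
\end{proof}

We will use Lemma~\ref{lem:tree} inside the block and averaging outside it. To pass gradually from one to the other, define
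\[\ell_u(X)=\min_w\big\{\dist(u,w)+(h_w(X)-0.7L)_+\big\},\qquad\omega_u=\chi(\ell_u).\]
Here $\chi$ equals $1$ on $[0,r/3]$, equals $0$ on $[2r/3,\infty)$, and is linear in between. For an edge $e=uv$, let $\Fc_e$ be generated by the spins outside $B_r(u)\cup B_r(v)$, and put $\omega_e=\Eb[\frac12(\omega_u+\omega_v)\mid\Fc_e]$.

By $(*)$, changing the spins in two balls of radius $r$ changes each $h_w$, and hence each $\ell_u$, by at most $1$. Also $|\ell_u-\ell_v|\leq\dist(u,v)$. Call $u$ \emph{heavy} if $h_u>0.7L$. For every $X$ and every edge $e=uv$, we obtain the following.
\begin{enumerate}[label=(W\arabic*)]
\item $|\omega_e-\omega_u|\leq6/r$.
\item If $\omega_e>0$, then $\ell_u,\ell_v\leq r$. If also $X\in\Omega_0$, then $e$ lies inside the block of $X$.
\item If $\omega_e<1$, then $\ell_u,\ell_v>0$, so $u$ and $v$ are heavy.
\end{enumerate}

\subsection{Edges inside the block}

\begin{lemma}\label{lem:inner}
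For every $f$,
\[\sum_e\Eb[\omega_eI_e]\geq-\sum_u\Eb\big[\omega_u\big((1-\gamma)M_u+(1-\eta)D_u\big)\big]-6\eta\Mc-\tfrac12\eta\Dc-o_n(1)\Qc.\]
\end{lemma}
\begin{proof}
We have $\sum_e|I_e|\leq\log n\sum_uM_u$. By Lemma~\ref{lem:unbalanced}, configurations outside $\Omega_0$ contribute $o_n(1)\Qc$. So it suffices to prove the inequality, without its last term, conditionally on a cell with block $B$. The conditional law is the hard-core model on an induced subgraph of $H[B]$. By (W2), only edges inside $B$ contribute.

We first partition $B$ at random, independently of $X$. By (P2) and the fractional form of Hall's theorem, each edge inside $B$ can divide a unit weight between its ends so that every vertex receives at most $1+\frac1{28r}$. After scaling by this factor, we have a fractional matching between edges and vertices. It is a convex combination of matchings, since the incidence graph is bipartite. Choose a matching accordingly and keep the matched edges. Each component of the kept edges has at most one cycle; delete a uniformly random edge from each cycle. Root the resulting trees, and delete the edges whose depth lies in a uniformly random residue class modulo $\sqrt r$.

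The remaining components partition $B$ into parts $T$ of diameter at most $2\sqrt r$. Each part induces a tree in $H$. Each edge inside $B$ lies within a part with probability at least $1-\frac1{28r}-\frac1{3\rho}-\frac1{\sqrt r}\geq1-\frac2{\sqrt r}$.

For a part $T$, let $\omega_T(X)$ be the minimum of $\omega_u(X')$ over $u\in T$ and over $X'$ agreeing with $X$ outside $T$. Then $0\leq\omega_u-\omega_T\leq9/\sqrt r$ for $u\in T$. Condition on the spins outside $T$, which determine $\omega_T$. Lemmas~\ref{lem:tree} and~\ref{lem:bochner} give
\begin{equation}\label{eq:part}
\sum_{e\subseteq T}\Eb[\omega_TI_e]\geq-\sum_{u\in T}\Eb\big[\omega_u\big((1-\gamma)M_u+D_u\big)\big].
\end{equation}
Let $\omega'_e$ be the average of $\sum_T\one\{e\subseteq T\}\omega_T$ over the random partition. For $e\subseteq B$, we have $|\omega_e-(1-\eta)\omega'_e|\leq\eta+17/\sqrt r\leq2\eta$. Hence
\[\sum_e\Eb[\omega_eI_e]\geq(1-\eta)\sum_{e\subseteq B}\Eb[\omega'_eI_e]-2\eta\sum_{e\subseteq B}\Eb|I_e|.\]
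Bound the first sum on the right by \eqref{eq:part}. The second is at most $\frac14\Dc+3\Mc$, by Lemma~\ref{lem:sparse} applied to the conditional model with $\beta=\frac14$.
\end{proof}

\subsection{Edges between heavy vertices}

\begin{lemma}\label{lem:outer}
For every $f$,
\[\sum_e\Eb[(1-\omega_e)I_e]\geq-\tfrac34\sum_u\Eb[(1-\omega_u)Q_u]-\big(\tfrac6r+o_d(1)\big)\Qc.\]
\end{lemma}
\begin{proof}
Fix an edge $e=uv$ and a conditioning on $\Fc_e$ with $\omega_e<1$. Write $\Eb^e$ for the conditional expectation. By (W3), $u$ and $v$ are heavy in every configuration consistent with the conditioning.

Let $T_u$ be the union of the branches of $B_r(u)$ other than the branch of $v$. Let $\nu_u$ be the conditional law of the spins on $T_u$ given $u\notin X$; it is a product over these branches. Let $A_u$ be the event that $N(u)\setminus\{v\}$ is unoccupied. Then
\begin{equation}\label{eq:heavy}
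\sum_{z\in N(u)\setminus\{v\}}\nu_u(z\in X)=s_u-x_{v\to u}\geq0.69L,\qquad\text{so}\quad\nu_u(A_u)\leq d^{-0.69}.
\end{equation}
Given that $v$ is free, and given all spins outside $T_u$, the spins on $T_u$ have law $\nu_u$. Let $\bar g_v$ be the average of $g_v$ over these spins, and let $\delta_v=g_v-\bar g_v$. Let $D_{v|u}=\sum_{z\in T_u}D_{v,z}$, and note that $\sum_{u\in N(v)}D_{v|u}\leq D_v$. Make the same definitions with $u$ and $v$ exchanged. (The dependence of $T_u,\bar g_u,\delta_u$ on $e$ is suppressed.) Then
\[I_e=\bar I_e+2pF_uF_v(g_u\delta_v+\delta_ug_v-\delta_u\delta_v),\qquad\text{where }\bar I_e=2pF_uF_v\bar g_u\bar g_v.\]

\noindent\emph{The fluctuations.}
Lemma~\ref{lem:tree} on $T_u$ gives $\Eb^e[F_v\delta_v^2]\leq\gamma^{-1}\Eb^eD_{v|u}$. Apply Lemma~\ref{lem:hardy} with $a=2$, taking the branches of $T_u$ as coordinates. Using \eqref{eq:heavy}, and Lemma~\ref{lem:tree} in each branch, we get
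\begin{equation}\label{eq:fl1}
\Eb^e[F_uF_v\delta_v^2]\leq O(1/L)\,\Eb^eD_{v|u}.
\end{equation}
We claim that also
\begin{equation}\label{eq:fl2}
\Eb^e[pN_uF_uF_v\delta_v^2]\leq(1+o_d(1))\,\Eb^eD_{v|u}.
\end{equation}
By \eqref{eq:fl1}, the event $p(N_u-1)<\sqrt L$ contributes $o_d(1)\Eb^eD_{v|u}$. On the complementary event, use \eqref{eq:star} with $h=\delta_v$ and $a=L^{-1/4}$. For $pk\geq\sqrt L$, \eqref{eq:Gamma} with $b=L^{-1/4}$ gives $p(k+1)\Gamma_a(pk)\leq1+o_d(1)$. Moreover $a\Eb^e[F_v\delta_v^2]=o_d(1)\Eb^eD_{v|u}$. This proves \eqref{eq:fl2}.

When $u$ and $v$ are free, we have
\[2p|g_u\delta_v|\leq\sqrt p\,\big(pN_u\delta_v^2+g_u^2/N_u\big),\qquad2p|\delta_u\delta_v|\leq\delta_u^2+\delta_v^2.\]
Apply \eqref{eq:fl1} and \eqref{eq:fl2}, multiply by the $\Fc_e$-measurable weight $1-\omega_e$, and sum over the edges. By (W1) and $\sqrt p<\frac34$,
\[\sum_e\Eb\big[(1-\omega_e)|I_e-\bar I_e|\big]\leq\tfrac34\sum_u\Eb[(1-\omega_u)Q_u]+\big(\tfrac6r+o_d(1)\big)\Qc.\]

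\noindent\emph{The averaged terms.}
It remains to show that $\sum_e\Eb[(1-\omega_e)\bar I_e]\geq-o_d(1)\Qc$. We compare this sum with an adjacency quadratic form. Define, without reference to any edge,
\[y_u=\one\{u\text{ is heavy}\}\,\Eb[F_ug_u\mid\Fc_u].\]
Since $\Pr(F_u=1\mid\Fc_u)\leq\emm^{-s_u}$, Cauchy--Schwarz gives
\begin{equation}\label{eq:y}
y_u^2\leq d^{-0.7}\,\Eb[M_u\mid\Fc_u].
\end{equation}

Return to the conditioning on $\Fc_e$, and let $Z=1+\lambda\nu_u(A_u)+\lambda\nu_v(A_v)\leq1+2d^{-0.69}$. The event $u,v\notin X$ has probability $1/Z$. Given this event, the spins on $T_u$ and $T_v$ have law $\nu_u\otimes\nu_v$, and $F_u=\one_{A_u}$. Also, $\bar g_u$ depends only on the spins on $T_u$. Hence $\Eb^ey_u=\Eb^e[F_ug_u]=\nu_u(\one_{A_u}\bar g_u)/Z$, and
\[\Eb^e\bar I_e=2pZ\,(\Eb^ey_u)(\Eb^ey_v).\]
Under the conditioning, $y_u$ is a function of the spins on $T_v$, and $y_v$ is a function of those on $T_u$. The spins on $T_u,u,v,T_v$ form a Markov chain in this order. So the correlation of $y_u$ and $y_v$ is, in absolute value, at most that of $X_u$ and $X_v$. The latter is at most $\lambda\sqrt{\nu_u(A_u)\nu_v(A_v)}\leq d^{-0.69}$. Therefore
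\[\big|\Eb^e\bar I_e-2p\Eb^e[y_uy_v]\big|\leq2d^{-0.69}\,\Eb^e[y_u^2+y_v^2].\]
Heavy vertices have degree at most $2d$. By \eqref{eq:y}, these errors sum to $O(d^{-0.39})\Mc$, so
\[\sum_e\Eb[(1-\omega_e)\bar I_e]\geq2p\,\Eb\sum_{e=uv}y_uy_v-2p\,\Eb\sum_{e=uv}\omega_e|y_uy_v|-o_d(1)\Mc.\]

By (P3) with $K=2d$, for every $X$ we have $\sum_{uv}y_uy_v\geq-\Ot(\sqrt d)\sum_uy_u^2$. If $X\in\Omega_0$, then by (W2) the edges with $\omega_e>0$ can be oriented with out-degrees at most $2$. For an edge directed from $v$ to $u$, use $2|y_uy_v|\leq\sqrt d\,y_v^2+y_u^2/\sqrt d$. This gives $\sum_e\omega_e|y_uy_v|\leq2\sqrt d\sum_uy_u^2$. By \eqref{eq:y}, both bounds have expectation $\Ot(d^{-0.2})\Mc$.

If $X\notin\Omega_0$, use $\sum_e|y_uy_v|\leq d\sum_uy_u^2$. In this case every configuration agreeing with $X$ outside $B_r(u)$ has $\operatorname{def}>n^{0.9}$. So \eqref{eq:y} and Lemma~\ref{lem:unbalanced} bound the contribution by $o_n(1)\Qc$.
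\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:large}]
Add the inequalities of Lemmas~\ref{lem:inner} and~\ref{lem:outer}. Since $\frac34\leq1-\gamma\leq1-\eta$, we obtain
\[\Ic\geq-\big(1-\gamma+6\eta+\tfrac6r+o_d(1)\big)\Mc-\big(1-\tfrac\eta2+\tfrac6r+o_d(1)\big)\Dc\geq-\big(1-\tfrac\eta4\big)\Mc-\Dc.\]
Lemma~\ref{lem:bochner} gives $\gap(H)\geq\eta/4$.
\end{proof}

\section{Proof of Theorem~\ref{thm:slow}}\label{sec:slow}

Let $\lambda>1$, so that $p=\lambda/(1+\lambda)>\frac12$. Fix $p'\in(\frac12,p)$, and let $\delta>0$ be small in terms of $\lambda$ and $p'$. By Frieze's theorem \cite{Frieze}, for large $d$, whp $G$ has an independent set $A$ with $i=[A]\geq(2-\delta)L$. Whp $G$ is also typical, so $i\leq2L$.

Let $j=\lceil p'|A|\rceil$. For $J\subseteq A$ with $|J|\geq j$, let $S_J$ be the set of vertices outside $A$ with no neighbour in $J$. By (P5) with $(\alpha,c)=(0,1)$,
\[[S_J]\big(p'(2-\delta)-1\big)L\leq i(L-i/2)\leq\delta iL/2.\]
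Hence $|S_J|\leq C\delta|A|$, where $C$ depends only on $p'$. So the independent sets $X$ with $X\cap A=J$ have total weight between $\lambda^{|J|}$ and $\lambda^{|J|}(1+\lambda)^{C\delta|A|}$.

Let $\mathcal A=\{X:|X\cap A|\geq j\}$. The chain can leave $\mathcal A$ only from $\partial\mathcal A=\{X:|X\cap A|=j\}$. If $\delta$ is small enough, the Chernoff bound gives
\[\frac{\mu_{G,\lambda}(\partial\mathcal A)}{\mu_{G,\lambda}(\mathcal A)}\leq(1+\lambda)^{C\delta|A|}\,\frac{\Pr(\operatorname{Bin}(|A|,p)=j)}{\Pr(\operatorname{Bin}(|A|,p)\geq j)}=\emm^{-\Omega(n)}.\]

By the conductance bound on the mixing time, it remains to check that $\mu_{G,\lambda}(\mathcal A)\leq\frac12$. Put $K=10\log(1+\lambda)$. The weight of $\mathcal A$ is at most $(1+\lambda)^{2|A|}\leq d^{0.4Kn/d}$. By (P4), for large $d$, every set $U$ with $[U]\leq K$ leaves at least $\frac12\emm^{-K}n$ other vertices with no neighbour in $U$. Choosing vertices one at a time, we find at least $(\emm^{-K}n/(2k))^k\geq d^{k/2}$ independent sets of size $k=\lfloor Kn/d\rfloor$. Hence $Z_{G,\lambda}\geq d^{k/2}$ and $\mu_{G,\lambda}(\mathcal A)=\emm^{-\Omega(n)}$. \qed

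\section{Proofs of the random graph properties}\label{sec:random}

For (P3) we use the following converse of the expander mixing lemma.

\begin{lemma}[{\cite[Lemma 3.3]{BL}}]\label{lem:BL}
Let $M$ be a real symmetric matrix with zero diagonal, whose rows have $\ell_1$-norm at most $\Delta$. Let $0<\alpha\leq\Delta$, and suppose that $|\one_A^{\mathsf T}M\one_B|\leq\alpha\sqrt{|A||B|}$ for all disjoint $A,B$. Then $\|M\|=O(\alpha(1+\log(\Delta/\alpha)))$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:typical}]
Properties (P2), (P3) and (P5) pass to induced subgraphs. Deleting at most $\log n$ vertices changes the sums in (P1) and (P4) by $O(\log^3n)$, and our bounds leave room for this. So it suffices to consider $G$ itself.

\medskip\noindent(P1) The bound on the maximum degree is standard. By the law of large numbers for the degrees, $\frac1n\sum_{v\in V_*}(1+\deg v)$ converges in probability to $\Eb[(1+Y)\one\{|Y-d|>d^{2/3}\}]$, where $Y\sim\Po(d)$. This is $\exp(-\Omega(d^{1/3}))\leq\frac14\emm^{-L^2/2}$.

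\medskip\noindent(P2) Put $c=\frac1{28r}$. The expected number of sets of size $s\leq nd^{-60r}$ spanning more than $(1+c)s$ edges is at most
\[\Big(\frac{\emm n}s\Big)^s\Big(\frac{\emm sd}{2n}\Big)^{(1+c)s}\leq\big(d^2(s/n)^c\big)^s.\]
The base is at most $d^{-1/7}$, and it tends to zero for each fixed $s$. So the sum over $s$ is $o_n(1)$.

\medskip\noindent(P3) For disjoint $A,B$ with $|A|\leq|B|$, let $e(A,B)$ count the edges between them, and put $\bar e=d|A||B|/n$. Whp all such pairs satisfy
\begin{equation}\label{eq:disc}
|e(A,B)-\bar e|=O\big(\sqrt{\bar eL|B|}+L|B|\big).
\end{equation}
For $|B|\leq\frac12nd^{-60r}$, this follows from (P2). For each larger size of $B$ there are $\exp(O(L|B|))$ pairs, and \eqref{eq:disc} follows from Bernstein's inequality and a union bound.

Let $G[S]$ have maximum degree at most $K$, where $K\geq L$. Applying \eqref{eq:disc} to two halves of $S$ shows that $[S]=O(K)$. Let $M$ be the adjacency matrix of $G[S]$ with $d/n$ subtracted from each off-diagonal entry. Its rows have $\ell_1$-norm $O(K)$. For disjoint $A,B\subseteq S$ with $|A|\leq|B|$, both $e(A,B)$ and $\bar e$ are $O(K|A|)$. With \eqref{eq:disc}, this gives
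\[|\one_A^{\mathsf T}M\one_B|=O\big(\sqrt{KL|A||B|}+\min\{K|A|,L|B|\}\big)=O\big(\sqrt{KL|A||B|}\big).\]
By Lemma~\ref{lem:BL}, $\|M\|=O(\sqrt{KL}\log(\emm K/L))$. The all-ones matrix is positive semidefinite, so the least eigenvalue of $G[S]$ is at least $-\|M\|-d/n$.

\medskip\noindent(P4) Fix $k,l$ and $s=|U|+|W|$, and put $h=s+n_0$. The number of pairs $(U,W)$ is at most $(2\emm n/h)^h\leq\emm^{0.6hL^2}$. For each pair, the number $Y_k$ of vertices $u\notin U\cup W$ with $\deg_Uu=k$ and $\deg_Wu=l$ is binomial. By Bernstein's inequality,
\[\Pr\big(|Y_k-\Eb Y_k|>\zeta\Eb Y_k+3hL^2/\zeta\big)\leq2\emm^{-hL^2}.\]
So whp none of these events occurs. Multiply the resulting bounds by $\psi(k)$ and sum over $k$. Replacing the binomial laws of the degrees by Poisson laws changes the mean by $O(d^2)$.

\medskip\noindent(P5) Fix the sizes of $A,J,S$ and the value of $e(A)$, and put $\sigma=[S]$. We give logarithms in units of $n/d$, up to $o_n(1)$.
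\begin{itemize}
\item The number of pairs $(A,J)$ has logarithm at most $i(L+1+\log2-\log i)$.
\item The number of sets $S$ has logarithm at most $\sigma(L+1-\log\sigma)\leq\sigma L+1$.
\item By Markov's inequality for $i^{-e(A)}$, the probability that $e(A)\leq an/d$ has logarithm at most $\min\{0,\ a\log i+\frac i2-\frac12i^2\}\leq\frac i2-(\frac12i^2-a\log i)_+$.
\item Independently, by the Chernoff bound, the probability of the degree condition on $S$ has logarithm at most $-\sigma c[J]$. Here we use $1-\alpha+\alpha\log\alpha\geq c$.
\end{itemize}
If the parameters violate the inequality in (P5), these four terms sum to less than $1-0.8i$. There are polynomially many choices of parameters, so whp no violation occurs.
\end{proof}

\end{document}
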